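\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pm}{\mathbb{P}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\CR}{\operatorname{CR}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\conn}[1]{\stackrel{#1}{\longleftrightarrow}}

\newtheorem{theorem}{Theorem}[section]
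\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The percolation function of two-dimensional excursion clouds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the vacant set of the random walk excursion cloud in the unit disk, a planar version of random interlacements, and of its Brownian scaling limit. Drewitz, Elias, Pr\'evost, Tykesson and Viklund located the phase transition at intensity $\pi/3$. We determine the entire percolation function: at intensity $u\le\pi/3$, the vacant cluster of the origin in the Brownian cloud reaches the unit circle with probability $\frac2{\sqrt3}\cos\big(\frac\pi6\sqrt{1+24u/\pi}\big)$. On the lattice, the probability of reaching the boundary itself converges to the same value, which proves a conjecture of these authors. We also identify the law of the cluster when it does not percolate, at every intensity, as the $\mathrm{SLE}_{8/3}$ loop measure weighted by an explicit function of the capacity. The resulting critical exponents coincide with those of the Gaussian free field on cable systems. The continuum results extend to clouds enlarged by a Brownian loop soup of any intensity up to the critical one.
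\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and main results}

The Brownian excursion cloud \cite{LW} is a Poisson process of Brownian paths in the unit disk $\D$ with both endpoints on $\partial\D$. It has an intensity parameter $u>0$. Its lattice counterpart is Sznitman's random interlacement process \cite{Sz} for the walk on $\D_n=n^{-1}\Z^2\cap\D$ killed on leaving the disk. We write $\V^u$ and $\V^u_n$ for the sets of points which no path visits in the two models.

Drewitz, Elias, Pr\'evost, Tykesson and Viklund \cite{DEPTV} proved that both vacant sets have a phase transition at $u=\pi/3$. In the continuum this value had been pointed out by Qian and Werner \cite[Section~5]{QW}. Two basic questions remained. First, the argument, which uses Schramm--Loewner evolution (SLE), decides whether percolation has positive probability. It does not give this probability, nor the behavior of the clusters at and near the critical point. Second, on the lattice it only produces vacant paths which come within distance $n^{-1/7}$ of the boundary. It is conjectured in \cite[Remark~2.11]{DEPTV} that the inner vertex boundary $\widehat\partial\D_n$ is reached for all $u<\pi/3$; this is proved there for small $u$.

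We answer both questions. Let
\begin{equation}\label{eq:theta}
\theta(u):=\frac2{\sqrt3}\cos\Big(\frac\pi6\sqrt{1+\frac{24u}\pi}\Big)\quad\text{for }u\le\frac\pi3,\qquad\theta(u):=0\quad\text{for }u\ge\frac\pi3.
\end{equation}

\begin{theorem}\label{the:main}
For all $u>0$,
\[
\lim_{n\to\infty}\Pm\big(0\conn{\V_n^u}\widehat\partial\D_n\big)=\Pm\big(0\conn{\V^u}\partial\D\big)=\theta(u).
\]
\end{theorem}

We obtain \eqref{eq:theta} from the law of the cluster $\CC^u$ of the origin in $\V^u$, see Theorem~\ref{the:cont}. The natural measure of its size is its capacity relative to $\D$, which is infinite exactly when $\CC^u$ reaches $\partial\D$.

\begin{theorem}\label{the:cap}
For all $u>0$, the law of $\capa(\CC^u)$ has an atom of mass $\theta(u)$ at $+\infty$, and on $(0,\infty)$ it has the density
\begin{equation}\label{eq:density}
\rho_u(y)=\frac{e^{\pi/(6y)}}{3\sqrt2\,y^{3/2}}\sum_{k\in\Z}(-1)^k\sum_{\pm}\exp\bigg(-y\Big(\sqrt{u+\tfrac\pi{24}(6k+1)^2}\pm\sqrt{\tfrac{3\pi}8}\Big)^2\bigg).
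\end{equation}
The capacity of the cluster of the origin in $\V^u_n$ converges in distribution to this law on $[0,\infty]$.
\end{theorem}

\begin{corollary}\label{cor:exponents}
Let $\xi(u):=\big(\sqrt{u+\pi/24}-\sqrt{3\pi/8}\big)^2$. As $y\to\infty$, locally uniformly in $u>0$,
\begin{equation}\label{eq:asymp}
\rho_u(y)=\frac{1+O(1/y)}{3\sqrt2}\,y^{-3/2}e^{-\xi(u)y}.
\end{equation}
With $u_*=\pi/3$, we have, respectively as $u\uparrow u_*$, as $y\to\infty$ and as $u\to u_*$,
\begin{gather*}
\theta(u)\sim\frac4{3\sqrt3}(u_*-u),\qquad \Pm\big(\capa(\CC^{u_*})>y\big)\sim\frac{\sqrt2}{3\sqrt y},\\
\E\big[\capa(\CC^u);\,\capa(\CC^u)<\infty\big]\sim\frac{\pi}{2\sqrt3\,|u-u_*|}.
\end{gather*}
\end{corollary}

\subsection{Relation to other models and earlier work}

On $\Z^d$, $d\ge3$, the phase transition for the vacant set of random interlacements is sharp \cite{DGRST}, but its critical behavior in low dimensions is not understood, and we prove nothing about it here. On trees the vacant cluster is a branching process \cite{Te}. Apart from trees, we know of no other setting where the percolation function of the interlacement vacant set has been computed.

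The closest solvable model is level set percolation for the Gaussian free field (GFF) on the cable system of a transient graph. There, Drewitz, Pr\'evost and Rodriguez \cite{DPR} obtained critical exponents from the explicit law of the cluster capacity. The percolation probability vanishes linearly at the critical level $h=0$, and the density of the capacity behaves like $y^{-3/2}e^{-h^2y/2}$ for large $y$. Since $\xi$ vanishes quadratically at $u_*$, Corollary~\ref{cor:exponents} exhibits the same behavior for a vacant set. The Gaussian identities behind \cite{DPR} are not available for our model.

Following \cite{DEPTV}, we also treat the cloud enlarged by the clusters of an independent Brownian loop soup, which is indexed by $\kappa\in[8/3,4]$. The plain cloud is the case $\kappa=8/3$. For $\kappa=4$ the enlarged cloud is a first passage set of the GFF \cite{ALS1}, and our formula for the percolation probability then also follows from the work of Aru, Lupu and Sep\'ulveda \cite{ALS2}. For $\kappa<4$ we believe it to be new.

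The integrable input is a theorem of Ang, Remy and Sun \cite{ARS}, which confirmed predictions of Cardy \cite{Ca}. It gives the joint law of the conformal radius and the modulus for Werner's measure on simple loops and for a loop of the conformal loop ensemble (CLE). Its proof uses Liouville quantum gravity, but we only need its statement. It has been applied to a single Brownian path by Cai and Xie \cite{CX}. Formulas of the same shape as \eqref{eq:touch} below were found for boundary conformal loop ensembles in \cite{LSYZ}, by conformal welding.

\subsection{Ideas of the proofs and outline}

Sample the cluster $\CC^u$, and then a simple loop around the origin inside it according to Werner's measure. The result is Werner's measure in $\D$, weighted by the probability $e^{-u\capa}$ that the cloud avoids the loop. This is a convolution equation for the law of $\CC^u$, where domains are multiplied by composing their Riemann maps. The equation has at most one solution, and for $u\ge\pi/3$ we can write one down using \cite{ARS}.

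For $u<\pi/3$ we do not solve the equation. Instead we observe that the law of $\CC^u$, restricted to clusters inside a fixed smaller disk, is analytic in $u$. The subcritical formula therefore describes the non-percolating clusters at all intensities, and the mass which it loses below $\pi/3$ is $\theta(u)$. This is analogous to reading off the survival probability of a Poisson branching process from the law of its total progeny.

On the lattice, the difficulty is that a vacant path has to cross about $\log n$ dyadic scales near the boundary, and the Brownian approximation is poor at the finest of them. We use this approximation only over a bounded number of scales at a time, to build a supercritical branching process of vacant paths. This connects any boundary box to $\widehat\partial\D_n$ with probability bounded below. To get the exact limit, we show that a large cluster lies next to many boxes which it has not entered, and that a small decrease of $u$ attaches it to a successful one. The last step is in the spirit of the sprinkling argument of \cite{HPS}. It suffices because $\theta$ is continuous.

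Sections~\ref{sec:discrete} and~\ref{sec:continuum} contain the definitions, the results which we quote, and the full statements. The continuum theorem is proved in Section~\ref{sec:contproof} and the discrete one in Section~\ref{sec:discproof}. Appendix~\ref{app:cle} compares the CLE loop with the SLE loop measure and is only needed when $\kappa>8/3$. Appendix~\ref{app:rw} collects random walk estimates.

The letters $c,C$ denote positive finite constants which may vary between lines. The constants $C_1,C_2$ are fixed.

\section{Definitions and results for the discrete model}\label{sec:discrete}

\subsection{Notation and the discrete excursion process}

We use the normalizations of \cite{DEPTV}. Let $B(z,r)$ be the open disk with center $z$ and radius $r$, and let $B(r)=B(0,r)$, $B_n(r)=B(r)\cap\D_n$ and $B_n(0)=\{0\}$. We write $\widehat\partial B_n(r)$ for the set of vertices of $B_n(r)$ with a lattice neighbor outside $B_n(r)$; for $r=1$ this is $\widehat\partial\D_n$. Lattice paths are nearest-neighbor paths.

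Let $P_x$ be the law of simple random walk on $n^{-1}\Z^2$ started at $x$ and killed when it leaves $\D_n$. The discrete excursion measure is
\[
\mu_n:=\sum_{x\in\widehat\partial\D_n}|\{y\notin\D_n:y\sim x\}|\,P_x .
\]
It is invariant under time reversal, and the number of visits to any given vertex has $\mu_n$-integral $4$. We often identify an excursion with the subset of $\D_n$ which it visits.

Take a Poisson process of labeled excursions with intensity $\mu_n\otimes\dd u$. Let $\omega^n_u$ be the family of excursions with label at most $u$, let $\V_n^u$ be the set of vertices which they do not visit, and let $\CC_n^u$ be the cluster of $0$ in $\V^u_n$. For $K\subset\D$ we have
\begin{equation}\label{eq:vacantn}
\Pm(K\cap\D_n\subset\V^u_n)=e^{-u\capa_n(K)},
\end{equation}
where $\capa_n(K)$ is the $\mu_n$-measure of the excursions meeting $K$. It equals the effective conductance between $K\cap\D_n$ and the complement of $\D_n$, for unit conductances.

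We quote the following coupling with the Brownian cloud $\omega_u$ of Section~\ref{sec:cloud}.

\begin{theorem}[{\cite[Theorem~4.5]{DEPTV}}]\label{the:coupling}
Fix $u>0$ and $r\in(1/2,1)$. There are couplings of $\omega_u^n$ and $\omega_u$ under which the following holds with probability tending to one. The excursions hitting $B(r)$ in the two clouds are in bijection. Started at their first visits to $B(r)$, and with the walks diffusively rescaled and linearly interpolated, two matched excursions stay within distance $(\log n)^2/n$ until both have left $B(r)$ for the last time.
\end{theorem}

\subsection{Discrete results}

\begin{theorem}\label{the:disc}
Let $u>0$. For every sequence $\eps_n\ge0$ tending to $0$,
\[
\lim_{n\to\infty}\Pm\big(0\conn{\V^u_n}\widehat\partial B_n(1-\eps_n)\big)=\theta(u).
\]
Moreover, $\capa_n(\CC_n^u)$ converges in distribution to $\capa(\CC^u)$ on $[0,\infty]$.
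\end{theorem}

For $u\ge\pi/3$, the probability that $B_n(r)$ is connected to $\widehat\partial B_n(1-\eps_n)$ tends to zero by \cite[Theorem~2.5]{DEPTV}. We therefore obtain the conjectured statement.

\begin{corollary}
For all $r\in[0,1)$ and all sequences $\eps_n\ge0$ tending to $0$, including $\eps_n\equiv0$,
\[
\liminf_{n\to\infty}\Pm\big(B_n(r)\conn{\V^u_n}\widehat\partial B_n(1-\eps_n)\big)>0\quad\text{if and only if}\quad u<\pi/3.
\]
\end{corollary}

\section{Definitions and results for the continuum models}\label{sec:continuum}

\subsection{Excursion clouds, loop soups and random domains}\label{sec:cloud}

Let $\mu$ be the Brownian excursion measure of $\D$, and let $\capa(A)$ be the $\mu$-measure of the excursions meeting $A$. We normalize $\mu$ by $\capa(B(r))=2\pi/\log(1/r)$. This measure is conformally invariant, and so also defines a cloud and a capacity $\capa_\HH$ in the upper half-plane $\HH$. As on the lattice, labels couple the Poisson processes $\omega_u$ of intensity $u\mu$. We let $\CI^u$ be the union of the excursions of $\omega_u$, and $\V^u=\D\setminus\CI^u$. For compact $K\subset\D$,
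\begin{equation}\label{eq:vacant}
\Pm(K\subset\V^u)=e^{-u\capa(K)}.
\end{equation}

Let $\CU$ be the set of simply connected domains $U$ with $0\in U\subset\D$. The component $\CC^u$ of $0$ in $\V^u$ a.s.\ belongs to $\CU$. For $U\in\CU$, let $f_U:\D\to U$ be the conformal map with $f_U(0)=0$ and $\CR(U):=f_U'(0)>0$. We give $\CU$ the $\sigma$-field generated by the Taylor coefficients of $f_U$.

If $\overline U\subset\D$, then $\capa(U)=\capa(\overline U)$ is the inverse of the extremal distance from $\overline U$ to $\partial\D$. For a Jordan domain it thus characterizes the conformal type of the annulus $\D\setminus\overline U$. By Gr\"otzsch's theorem, for each $L<\infty$ there is $r<1$ such that
\begin{equation}\label{eq:grotzsch}
U\in\CU\text{ and }\capa(U)\le L\quad\Longrightarrow\quad\overline U\subset B(r).
\end{equation}
In particular $\capa(U)=\infty$ if and only if $\overline U$ meets $\partial\D$.

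For measures $\nu,\nu'$ on $\CU$, let $\nu*\nu'$ be the image of $\nu\otimes\nu'$ under $(U,V)\mapsto f_U(V)$. The Riemann map of $f_U(V)$ is $f_U\circ f_V$, and so
\begin{equation}\label{eq:mult}
\widehat{\nu*\nu'}=\widehat\nu\,\widehat{\nu'},\qquad\text{where }\widehat\nu(s):=\int\CR(U)^s\,\nu(\dd U).
\end{equation}
We also use this notation for signed combinations of measures which integrate $\CR$. Such a combination $\nu$ is understood through the finite signed measure $\CR\cdot\,\nu$.

Now fix $\kappa\in[8/3,4]$. Let $\CL$ be an independent Brownian loop soup in $\D$ of intensity $\lambda=(8-3\kappa)(\kappa-6)/(4\kappa)\in[0,1/2]$. Let $\V^{u,\lambda}$ be the complement in $\D$ of the closure of the union of $\CI^u$ and the loop clusters meeting $\CI^u$. Let $\CC^{u,\lambda}$ be its component containing $0$. We say that $0$ is connected to $\partial\D$ in $\V^{u,\lambda}$ if the closure of $\CC^{u,\lambda}$ meets $\partial\D$.

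For $\lambda>0$ we need the following facts from \cite[Sections~9--11]{SW}. The filling of a cluster is its closure together with all bounded complementary components, and the cluster surrounds $0$ if its filling contains $0$. The closures of the clusters are compact in $\D$, and only finitely many have diameter above any given positive value. There is an outermost cluster surrounding $0$. Its outer boundary is a Jordan curve, distributed as the outermost $\mathrm{CLE}_\kappa$ loop around $0$. Finally, for $D\in\CU$, remove from $D$ the closure of the union of the fillings of the clusters not contained in $D$. Let $D^*=D^*(\CL)$ be the component of $0$ in what remains, or $D^*=\varnothing$ if $0$ has been removed. Then, given $D^*\neq\varnothing$, the loops in $D^*$ form a loop soup in $D^*$. We write $\sK_D$ for the law of $D^*$ restricted to $\{D^*\ne\varnothing\}$.

Let $H$ be the event that the outermost cluster surrounding $0$ does not meet $\CI^u$. Percolation can only occur on $H$. Almost surely, $(\CC^u)^*$ equals $\CC^{u,\lambda}$ on $H$ and is empty otherwise. When $\lambda=0$, $H$ is the whole space and $D^*=D$.

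\subsection{Conformal restriction and SLE loops}

We identify a simple loop around $0$ with the Jordan domain which it bounds. For $\kappa>8/3$, let $\sP$ be the law of the outermost $\mathrm{CLE}_\kappa$ loop around $0$ in $\D$. For $\kappa=8/3$, let $\sP$ be Werner's measure \cite{We} on simple loops, restricted to the loops in $\D$ which surround $0$. In both cases,
\begin{equation}\label{eq:restriction}
(\sK_D*\sP)(\dd V)=\I\{\overline V\subset D\}\,\sP(\dd V)\qquad\text{for all }D\in\CU.
\end{equation}
For $\kappa>8/3$ this follows from the property of $D^*$ just quoted. For $\kappa=8/3$ it is conformal restriction.

Let $\Lambda_D(A,A')$ be the Brownian loop measure of the loops in $D$ meeting both $A$ and $A'$. The $\mathrm{SLE}_\kappa$ loop measures have the following properties.

\begin{theorem}[{\cite{We}, \cite[Section~5]{Zh}}]\label{the:zhan}
There are non-zero $\sigma$-finite measures $\sM_D$ on simple loops in $D$, indexed by all domains $D\subset\D$, simply connected or not, such that any conformal map from $D$ onto $D'$ sends $\sM_D$ to $\sM_{D'}$, and
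\begin{equation}\label{eq:mks}
\sM_{D'}(\dd\eta)=\I\{\eta\subset D'\}\,e^{\lambda\Lambda_D(\eta,D\setminus D')}\,\sM_D(\dd\eta)\qquad\text{for }D'\subset D.
\end{equation}
On loops in $B(r)$, $r<1$, the measure $\sM_\D$ has a bounded density with respect to the whole-plane $\mathrm{SLE}_\kappa$ loop measure. The latter is scale invariant, and gives finite mass to the loops in $\D$ whose diameter exceeds any given positive number.
\end{theorem}

\begin{lemma}\label{lem:cle}
There is a positive function $\psi$ on annuli, depending only on their conformal type, such that $\sP(\dd V)=\psi(\D\setminus\overline V)\,\sM_\D(\dd V)$ on loops surrounding $0$.
\end{lemma}

For $\kappa=8/3$ the function $\psi$ is constant. For $\kappa>8/3$ the lemma is close to results of \cite{KW,CG}, and we give a proof in Appendix~\ref{app:cle}.

To state the integrable input, put
\begin{equation}\label{eq:param}
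g:=\frac4\kappa,\qquad\chi:=\pi\Big(1-\frac\kappa4\Big),\qquad x_s:=\sqrt{\frac{\pi^2\kappa s}2-\chi^2},\qquad t(U):=\frac4{\pi\kappa\capa(U)}.
\end{equation}
The number $x_s$ is positive for $s\ge1$. For smaller $s$ it may be imaginary, but it then only appears in even functions. Quotients such as $x/\sinh x$ are extended by continuity. With $p_t(a):=(4\pi t)^{-1/2}e^{-a^2/(4t)}$, define for $u\ge0$, $k\in\Z$ and $t>0$
\begin{equation}\label{eq:zq}
\begin{gathered}
b_k=b_k(u):=\sqrt{\big((2k+1)g-1\big)^2+\frac{16u}{\pi\kappa}},\\
z_u(t):=\sum_{k\in\Z}(-1)^kp_t(b_k),\qquad q_u(t):=\sum_{k\in\Z}(-1)^k\big(p_t(b_k-g)+p_t(b_k+g)\big).
\end{gathered}
\end{equation}
We will use the elementary identities, valid for $x>0$,
\begin{equation}\label{eq:laplace}
\int_0^\infty e^{-tx^2}p_t(a)\,\dd t=\frac{e^{-|a|x}}{2x},\qquad\sum_{k\in\Z}(-1)^ke^{-b_k(0)x}=\frac{\sinh x}{\cosh gx}.
\end{equation}

\begin{theorem}[\cite{ARS}]\label{the:ars}
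There is $c_\kappa\in(0,\infty)$ such that for all $s\ge0$ and all measurable $F\ge0$,
\begin{equation}\label{eq:ars}
\int F(t(V))\CR(V)^s\,\sP(\dd V)=c_\kappa\frac{x_s}{\sinh x_s}\int_0^\infty F(t)\,e^{-tx_s^2}z_0(t)\,\dd t.
\end{equation}
\end{theorem}

Let us match this with \cite{ARS}, where the variable is $\mathrm{Mod}=1/\capa(V)$, so that $2\pi s\,\mathrm{Mod}=t(V)(x_s^2+\chi^2)$. For the CLE loop it is shown there that $\E[e^{-2\pi s\,\mathrm{Mod}}]$ is proportional to $\sinh x_s/(x_s\cosh gx_s)$. By Theorem~1.8 there, $e^{2\pi\mathrm{Mod}}\CR$ is independent of $\mathrm{Mod}$, and its $s$-th moment is proportional to $x_s/\sinh x_s$. Inverting the Laplace transform with \eqref{eq:laplace} gives \eqref{eq:ars}, with $c_\kappa=2\cos(g\chi)$. The case $\kappa=4$ is due to \cite{ALS2}. For Werner's measure see also \cite[Theorem~2.1]{CX}; in this case $z_0(t)$ is a constant multiple of the Dedekind function $\eta(2i\,\mathrm{Mod})$.

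The function $z_0$ is analytic, non-negative and not identically zero. Hence $z_0(t(V))>0$ for $\sP$-almost every $V$.

\subsection{Continuum results}

\begin{theorem}\label{the:cont}
Let $\kappa\in[8/3,4]$ and $u>0$. On domains $U\in\CU$ of finite capacity,
\begin{equation}\label{eq:law}
\Pm\big(H,\ \CC^{u,\lambda}\in\dd U\big)=\frac{q_u(t(U))}{c_\kappa z_0(t(U))}\,\sP(\dd U).
\end{equation}
Moreover, with $a(u):=(g-b_0(u))_+=\frac1\kappa\big(4-\sqrt{(4-\kappa)^2+16\kappa u/\pi}\,\big)_+$, we have for all $s\ge0$
\begin{equation}\label{eq:touch}
\E\Big[\CR(\CC^{u,\lambda})^s;\ 0\conn{\V^{u,\lambda}}\partial\D\Big]=\frac{\sinh(a(u)x_s)}{\sinh x_s}.
\end{equation}
In particular,
\begin{equation}\label{eq:thetakappa}
\Pm\big(0\conn{\V^{u,\lambda}}\partial\D\big)=\frac{\sin(a(u)\chi)}{\sin\chi}.
\end{equation}
\end{theorem}

\begin{remark}
\begin{enumerate}[1)]
\item We have $a(u)>0$ exactly when $u<(8-\kappa)\pi/16$. This recovers the critical value of \cite[Theorem~3.8]{DEPTV}, which our proof does not use. For $\kappa=4$, the right-hand side of \eqref{eq:thetakappa} is $(1-2\sqrt{u/\pi})_+$.
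\item By \eqref{eq:law}, conditionally on a finite value of its capacity, the law of $\CC^u$ does not depend on $u$.
\end{enumerate}
\end{remark}

\begin{proof}[Proof of Theorems~\ref{the:main} and~\ref{the:cap} and Corollary~\ref{cor:exponents}, given Theorems~\ref{the:disc} and~\ref{the:cont}]
Take $\kappa=8/3$. Then $g=3/2$, $\chi=\pi/3$ and $2b_k=\sqrt{(6k+1)^2+24u/\pi}$, and \eqref{eq:thetakappa} becomes \eqref{eq:theta}. By \eqref{eq:law}, and \eqref{eq:ars} with $s=0$, the variable $t(\CC^u)$ has density $\frac\chi{\sin\chi}e^{\chi^2t}q_u(t)$ on $(0,\infty)$. Substituting $t=3/(2\pi y)$ gives \eqref{eq:density}. The lattice statements are contained in Theorem~\ref{the:disc}.

For $u>0$ and $k\ne0$ we have $b_k-g>|b_0-g|$, since $b_k>\max(b_0,5/2)$ and $b_0>1/2$. The term with $k=0$ and the minus sign therefore dominates \eqref{eq:density} exponentially, which gives \eqref{eq:asymp}. The remaining assertions follow by differentiating \eqref{eq:theta} and integrating \eqref{eq:asymp}, using $\xi(u)\sim\frac2{3\pi}(u-u_*)^2$.
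\end{proof}

\section{The law of the continuum cluster}\label{sec:contproof}

In this section we prove Theorem~\ref{the:cont}. Let $\sQ_u:=\Pm(H,\,\CC^{u,\lambda}\in\cdot\,)$, a measure on all of $\CU$. Let $\nu_u$ be the right-hand side of \eqref{eq:law}. We do not yet know that $\nu_u$ is positive.

\subsection{A convolution equation}

Since $\sQ_u=\E[\sK_{\CC^u}]$, we can apply \eqref{eq:restriction} with $D=\CC^u$ and average. The event $\overline V\subset\CC^u$ is the same as $\overline V\subset\V^u$, so \eqref{eq:vacant} gives
\begin{equation}\label{eq:convolution}
(\sQ_u*\sP)(\dd V)=e^{-u\capa(V)}\,\sP(\dd V).
\end{equation}
Let $s\ge1$ and $x=x_s$. By \eqref{eq:laplace} and \eqref{eq:ars} we have $\widehat\sP(s)=c_\kappa/(2\cosh gx)$. By \eqref{eq:param} and \eqref{eq:zq}, multiplying $\sP$ by $e^{-u\capa}=e^{-4u/(\pi\kappa t)}$ replaces $z_0$ by $z_u$ in \eqref{eq:ars}. Hence \eqref{eq:mult} and \eqref{eq:convolution} yield, for all $u>0$,
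\begin{equation}\label{eq:Qhat}
\widehat\sQ_u(s)=\frac{\cosh gx}{\sinh x}\sum_{k}(-1)^ke^{-b_kx}=\frac1{2\sinh x}\sum_k(-1)^k\big(e^{-(b_k-g)x}+e^{-(b_k+g)x}\big).
\end{equation}
Integrating $q_u$ term by term, we see in the same way that $|\nu_u|$ integrates $\CR$ and that
\begin{equation}\label{eq:nuhat}
\widehat\nu_u(s)=\frac1{2\sinh x}\sum_k(-1)^k\big(e^{-|b_k-g|x}+e^{-(b_k+g)x}\big).
\end{equation}
Since $g\ge1$, we have $b_k\ge g$ for all $k\ne0$. The two series can thus only differ at $k=0$, and
\begin{equation}\label{eq:defect}
\widehat\sQ_u(s)-\widehat\nu_u(s)=\frac{\sinh(a(u)x_s)}{\sinh x_s}\qquad\text{for all }s\ge1.
\end{equation}

It remains to show that $\nu_u$ is exactly the non-percolating part of $\sQ_u$. We first check that \eqref{eq:convolution} determines $\sQ_u$.

\begin{lemma}\label{lem:cancel}
If $\nu$ is a signed measure on $\CU$ with $\int\CR\,\dd|\nu|<\infty$ and $\nu*\sP=0$, then $\nu=0$.
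\end{lemma}

\begin{proof}
Write $f_U(z)=\sum_{j\ge1}\alpha_j(U)z^j$, so that $|\alpha_j|\le1$ and $\alpha_1=\CR$. Expanding $f_U\circ f_V$ gives
\[
\alpha_j(f_U(V))=\alpha_j(U)\CR(V)^j+\sum_{i<j}\alpha_i(U)\beta_{i,j}(V),
\]
with bounded functions $\beta_{i,j}$. Give weight $j$ to both $\alpha_j$ and $\overline{\alpha_j}$. If $\Pi$ is a monomial in these variables of total weight $w\ge0$, then
\[
\Pi(f_U(V))=\Pi(U)\CR(V)^w+\sum_{\Pi'}\Pi'(U)\beta_{\Pi'}(V),
\]
where the sum runs over finitely many monomials of weight less than $w$ and the $\beta_{\Pi'}$ are bounded. Multiply by $\CR(U)\CR(V)$ and integrate against $\nu\otimes\sP$. The left-hand side gives zero. Since $0<\widehat\sP(w+1)<\infty$, induction on $w$ shows that $\int\Pi\CR\,\dd\nu=0$ for every monomial $\Pi$. By the Stone--Weierstrass theorem on $\overline\D{}^{\,\mathbb N}$, the image of $\CR\cdot\,\nu$ under $(\alpha_j)_{j\ge1}$ vanishes. Hence $\nu=0$.
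\end{proof}

Call a signed measure \emph{radial} if it has the form $F(t(V))\sP(\dd V)$ and its total variation integrates $\CR$. By \eqref{eq:ars} and uniqueness of Laplace transforms,
\begin{equation}\label{eq:radialunique}
\text{a radial measure $\nu$ is determined by }\widehat\nu(s),\ s\ge1.
\end{equation}

\begin{lemma}\label{lem:radial}
If $\nu$ is radial, then so is $\nu*\sP$.
\end{lemma}

\begin{proof}
We may assume that $\nu\ge0$. Integrability follows from \eqref{eq:mult}. By Lemma~\ref{lem:cle} we can write $\nu(\dd U)=\varphi(\D\setminus\overline U)\sM_\D(\dd U)$, where $\varphi$ depends only on the conformal type of the annulus. By conformal invariance, $\nu*\sP$ is the $V$-marginal of the measure
\[
\varphi(\D\setminus\overline U)\,\psi(U\setminus\overline V)\,\sM_\D(\dd U)\,\sM_U(\dd V)
\]
on pairs of Jordan domains with $0\in V$ and $\overline V\subset U$. On such pairs, two applications of \eqref{eq:mks} give
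\[
\sM_\D(\dd U)\,\sM_U(\dd V)=e^{\lambda\Lambda_\D(\partial U,\partial V)}\,\sM_\D(\dd U)\,\sM_\D(\dd V)=\sM_\D(\dd V)\,\sM_{\D\setminus\overline V}(\dd U).
\]
The density of $\nu*\sP$ with respect to $\sM_\D(\dd V)$ is therefore
\[
\int\varphi(\D\setminus\overline U)\,\psi(U\setminus\overline V)\,\sM_{\D\setminus\overline V}(\dd U),
\]
where $\partial U$ ranges over the non-contractible loops of the annulus $\D\setminus\overline V$. The integrand only involves the conformal types of the two annuli into which $\partial U$ cuts $\D\setminus\overline V$. By Theorem~\ref{the:zhan}, the integral depends only on the conformal type of $\D\setminus\overline V$, that is, on $t(V)$. Since $\psi>0$, the claim follows from Lemma~\ref{lem:cle}.
\end{proof}

\begin{proposition}\label{prop:subcritical}
If $a(u)=0$, then $\sQ_u=\nu_u$.
\end{proposition}

\begin{proof}
The measures $\sQ_u*\sP$ and $\nu_u*\sP$ are radial, by \eqref{eq:convolution} and Lemma~\ref{lem:radial} respectively. Their transforms agree by \eqref{eq:mult} and \eqref{eq:defect}, so they are equal by \eqref{eq:radialunique}. Now apply Lemma~\ref{lem:cancel} to $\sQ_u-\nu_u$.
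\end{proof}

\subsection{Continuation through the critical point}

\begin{lemma}\label{lem:analytic}
Let $r<1$ and let $E\subset\{U\in\CU:\overline U\subset B(r)\}$ be measurable. Then $u\mapsto\sQ_u(E)$ extends analytically to $\{\Re u>0\}$.
\end{lemma}

\begin{proof}
For $r'\in(r,1)$, let $N$ be the number of loop clusters meeting both $B(r)$ and $\D\setminus\overline{B(r')}$. The clusters are locally finite and have compact closures, so we can choose $r'$ with $\Pm(N\ge1)\le1/4$. Distinct clusters provide disjoint finite chains of loops. The BK inequality for Poisson processes \cite{vdB} thus gives $\Pm(N\ge j)\le4^{-j}$, and so $\E[3^N]<\infty$.

Condition on $\CL$. Call an excursion inner if it meets $\overline{B(r')}$, and outer otherwise. Let $S$ be the set of those among the $N$ crossing clusters which are hit by an outer excursion. The inner excursions and $S$ determine $\V^{u,\lambda}\cap B(r)$. On $H\cap\{\CC^{u,\lambda}\in E\}$ the outermost cluster surrounding $0$ lies in $B(r)$, so they also determine this event.

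By inclusion--exclusion, the probability $\pi_{S_0}(u)$ that $S=S_0$ is a sum of $2^{|S_0|}$ terms $\pm e^{-uy}$, with numbers $y\ge0$ not depending on $u$. The inner excursions are independent of $S$, and their number is Poisson with mean $uM$, where $M=\capa(B(r'))$. Hence
\[
\sQ_u(E)=\E\Big[\sum_{S_0}\pi_{S_0}(u)\,e^{-uM}\sum_{j\ge0}\frac{(uM)^j}{j!}\,\gamma_{j,S_0}\Big],
\]
where $\gamma_{j,S_0}\in[0,1]$ depends on $\CL$ but not on $u$. The integrand is entire in $u$, and for $\Re u>0$ its modulus is at most $3^Ne^{|u|M}$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:cont}]
Let $\eps>0$ and let $E\subset\{\eps\le t(U)\le1/\eps\}$ be measurable. By \eqref{eq:ars} with $s=0$, we have $\nu_u(E)=\int_\eps^{1/\eps}h_E(t)q_u(t)\,\dd t$ for a bounded function $h_E$ not depending on $u$. Moreover,
\[
p_t(b-g)+p_t(b+g)=(\pi t)^{-1/2}e^{-(b^2+g^2)/(4t)}\cosh\frac{gb}{2t}
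\]
is an entire function of $b^2$, and $b_k(u)^2$ is affine in $u$. The series $q_u(t)$ converges uniformly for $t\in[\eps,1/\eps]$ and bounded complex $u$. So $u\mapsto\nu_u(E)$ is entire.

By \eqref{eq:grotzsch} and Lemma~\ref{lem:analytic}, $\sQ_u(E)$ is analytic on $\{\Re u>0\}$. The two functions agree for large real $u$ by Proposition~\ref{prop:subcritical}, and hence for all $u>0$. Letting $\eps\to0$ proves \eqref{eq:law}.

It follows that $\sQ_u-\nu_u$ is the law of $\CC^{u,\lambda}$ restricted to the percolation event. So \eqref{eq:defect} is \eqref{eq:touch} for $s\ge1$. Both sides of \eqref{eq:touch} are analytic on $(0,\infty)$ and continuous at $0$. For the right-hand side this holds because it is meromorphic in $x_s^2$ with poles only in $(-\infty,-\pi^2]$, while $x_s^2\ge-\chi^2>-\pi^2$. Thus \eqref{eq:touch} holds for all $s\ge0$, and $x_0=i\chi$ gives \eqref{eq:thetakappa}.
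\end{proof}

\section{The discrete percolation function}\label{sec:discproof}

We now prove Theorem~\ref{the:disc}. There are no loop soups in this section. A \emph{polygon} means a finite union of closed dyadic squares.

\subsection{Clusters away from the boundary}

The stability of Brownian intersections used in the next proof is well known; compare \cite{BCL} and the proof of \cite[Theorem~4.8]{DEPTV}, which follows an argument of Lupu.

\begin{proposition}\label{prop:upper}
For $u>0$ and $r\in(1/2,1)$,
\[
\liminf_{n\to\infty}\Pm\big(\CC_n^u\subset B(r)\big)\ge\Pm\big(\overline{\CC^u}\subset B(r)\big).
\]
Moreover, $\capa_n(\CC_n^u)$ converges in distribution to $\capa(\CC^u)$ on $[0,\infty]$.
\end{proposition}

\begin{proof}
After their first visits to $B(r)$, the excursions of $\omega_u$ hitting $B(r)$ are finitely many independent Brownian motions. A \emph{piece} of order $l$ is the restriction of one of them to a time interval $[j2^{-l},(j+1)2^{-l}]$. We claim that a.s., if two pieces of the same order inside $B(r)$ intersect, then they still intersect after any sufficiently small uniform perturbation of the paths.

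This is clear for consecutive pieces of one path. Otherwise call the pieces $\gamma$ and $\gamma'$, with $\gamma'$ the later one if they belong to the same path. Let $\sigma$ be the first time at which $\gamma'$ hits $\gamma$. A.s.\ it is not the final time of $\gamma'$, as $\gamma$ has zero area. By the strong Markov property, scaling and Blumenthal's law, there are arbitrarily small $\varrho$ with the following property: just after $\sigma$, the piece $\gamma'$ runs around the annulus $\{\varrho<|z-\gamma'(\sigma)|<2\varrho\}$ and crosses itself, in such a way that every path within uniform distance $c\varrho$ separates the two boundary circles. For small $\varrho$, every path close to $\gamma$ crosses this annulus. The claim follows.

Suppose now that $\overline{\CC^u}\subset B(r)$. Let $\eps>0$ be less than a tenth of the distance from $\partial\CC^u$ to $\{0\}\cup\partial B(r)$, and take $l$ so that all pieces of order $l$ have diameter less than $\eps$. The union of the pieces meeting $\partial\CC^u$ separates $0$ from $\infty$. By Borsuk's separation criterion, it carries no continuous branch of the argument. There is such a branch on each piece, and on the union of any two intersecting pieces. So there is a cycle of these pieces, consecutive ones intersecting, along which the argument changes by a non-zero multiple of $2\pi$.

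Use the coupling of Theorem~\ref{the:coupling}. By the claim, outside an event of vanishing probability, the edges traversed by $\omega_u^n$ contain a closed curve within distance $2\eps$ of $\partial\CC^u$ which winds around $0$. No vacant lattice path crosses this curve, and the first assertion follows.

Every excursion meeting $\CC_n^u$ must also cross the curve. Hence $\capa_n(\CC_n^u)\le\capa_n(K)$ for any polygon $K$ containing the $3\eps$-neighborhood of $\CC^u$. Conversely, let $K'\subset\CC^u\cap B(r)$ be a polygon whose interior is connected and contains $0$. Then $K'\cap\D_n\subset\CC_n^u$ outside an event of vanishing probability, whether or not $\CC^u$ percolates. As $r\to1$, the supremum of $\capa(K')$ over such polygons tends to $\capa(\CC^u)$. The second assertion now follows from Lemma~\ref{lem:capconv}, by letting $n\to\infty$, $\eps\to0$ and $r\to1$.
\end{proof}

\subsection{Boundary boxes}

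The \emph{height} of $z\in\D$ is $-\log|z|$. We consider the half-open dyadic arcs $I$ of $\R/2\pi\Z$. An arc of generation $j$ has length $\delta_I=\delta_j:=2\pi2^{-j}$, a midpoint $x_I$, and a parent $I^+$ if $j\ge1$. Using the chart $\phi_I(w)=\exp(i(x_I+\delta_Iw))$, $w\in\HH$, define
\begin{align*}
Q_I&:=\phi_I\big([-\tfrac12,\tfrac12)\times(\tfrac12,1]\big),\\
Z_I&:=\phi_I\big((-\tfrac14,\tfrac14)\times(0,\tfrac1{32}]\big),\\
G_I&:=\phi_I\big([-\tfrac18,\tfrac18]\times(0,1]\big)\cup\phi_I\big([-2,2]\times[\tfrac14,3]\big).
\end{align*}
For the arc of generation $0$, we let $Q_I$ instead be the disk of all points of height greater than $\delta_0/2$. The boxes $Q_I$ then partition $\D$. We call the two parts of $G_I$ its \emph{stem} and its \emph{head}.

An arc is \emph{admissible} if its generation is at least $j_0$ and $n\delta_I\ge n_0$, where $j_0$ and $n_0$ are large constants fixed in Proposition~\ref{prop:arm}. For an admissible arc, any two vertices of $Q_I\cup Q_{I^+}$ are joined by a lattice path in the head of $G_I$.

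Let $W_I$ be the set of discrete excursions contained in $Z_I$. Let $B_I$ be the set of excursions which meet $G_I$ and are not in $W_I$; we say that these \emph{block} $I$. We have
\begin{equation}\label{eq:disjoint}
G_I\cap Z_J=\varnothing,\quad\text{and so}\quad B_I\cap W_J=\varnothing,\qquad\text{if }I\cap J=\varnothing.
\end{equation}
Indeed, the stem of $G_I$ lies over $I$. Its head can meet $Z_J$ only if $\delta_J/32\ge\delta_I/4$ and $\delta_J/4\le3\delta_I/2$, which is impossible.

Let $S_I^u$ be the event that some lattice path in $G_I$ joins $Q_I$ to $\widehat\partial\D_n$ and avoids the excursions of $\omega_u^n\cap W_I$. Since $Z_I$ does not meet the head of $G_I$,
\begin{equation}\label{eq:glue}
\text{on $S^u_I$, such a path starts from every vertex of $Q_I\cup Q_{I^+}$.}
\end{equation}
If in addition no excursion of $\omega^n_u$ blocks $I$, then these paths lie in $\V^u_n$.

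For a family $\CF$ of pairwise disjoint admissible arcs, let $w_\CF(e)$ be the number of arcs of $\CF$ blocked by the excursion $e$. The following estimates are proved in Appendix~\ref{app:rw}.

\begin{lemma}\label{lem:block}
There are absolute constants $c,C,C_1,C_2$ such that the following holds once $j_0$ and $n_0$ are large enough.
\begin{enumerate}[a)]
\item $\mu_n(B_I)\le C_1$ for every admissible $I$.
\item $\int(e^{cw_\CF}-1)\,\dd\mu_n\le C|\CF|$ for every family $\CF$ as above.
\item Let $m\ge j_0$ and $n\delta_{m+1}\ge n_0$. Outside a set of excursions of $\mu_n$-measure at most $C2^{-m}$, we have $w_\CF\le C_2m$ simultaneously for all such families whose arcs have generation at most $m+1$.
\end{enumerate}
\end{lemma}

We transfer continuum events to the lattice as follows. Let $(K_i)$ be a countable family of polygons in $\D$. By \eqref{eq:vacantn}, \eqref{eq:vacant}, Lemma~\ref{lem:capconv} and inclusion--exclusion,
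\begin{equation}\label{eq:transfer}
\lim_{l\to\infty}\lim_{n\to\infty}\Pm\big(\exists\, i\le l:\ K_i\cap\D_n\subset\V_n^u\big)=\Pm\big(\exists\, i:\ K_i\subset\V^u\big).
\end{equation}
The same holds for polygons in $\HH$. In that case $K_i$ is replaced by $\phi_I(K_i)$ on the left, the inner limit is taken as $\delta_I\to0$ and $n\delta_I\to\infty$, and the right-hand side refers to the cloud in $\HH$.

We next show that a percolating continuum cluster reaches many boxes. We work in one of two settings:
\begin{enumerate}[i)]
\item the cloud in $\D$, with $O=\D$, $z_0=0$ and the boxes $Q_I$;
\item the cloud in $\HH$, with $O=(-\frac1{16},\frac1{16})\times(0,1)$ and $z_0=\frac34i$. Here the height is the imaginary part, $\delta_j=2^{-j}$, and the boxes of generation $j$ are $[k\delta_j,(k+1)\delta_j)\times(\delta_j/2,\delta_j]$, $k\in\Z$.
\end{enumerate}
Let $N_j^u$ be the number of boxes of generation $j$ whose interior can be reached from $z_0$ by a path in $\V^u\cap O$ which stays at height greater than $\delta_j/2$.

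\begin{lemma}\label{lem:many}
Let $u<\pi/3$. The probability that $N_j^u\to\infty$ is at least $\theta(u)$ in setting i), and is positive in setting ii).
\end{lemma}

\begin{proof}
Take $v\in(u,\pi/3)$. Let $E_v$ be the event that the component of $z_0$ in $\V^v\cap O$ has points of arbitrarily small height. On $E_v$ we have $N_j^v\ge1$ for all large $j$. We show that $N_j^u\to\infty$ a.s.\ on $E_v$.

Condition on $\omega_u$, and suppose that $N^u_j\le N$ for infinitely many $j$. For a box of large generation $j$, consider the excursions which make a closed loop around it and have maximal height in $(\delta_j,2\delta_j)$. By conformal invariance and restriction of $\mu$, their measure is at least some $c>0$. By the FKG inequality, with probability at least $(1-e^{-c(v-u)})^N$, each of the $N_j^u$ reached boxes is surrounded by such an excursion of $\omega_v\setminus\omega_u$. In that case $N_j^v=0$. Different values of $j$ involve disjoint sets of excursions, so this happens infinitely often, and $E_v$ fails.

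In setting i) we have $\Pm(E_v)=\theta(v)$ by Theorem~\ref{the:cont}, and we let $v\downarrow u$.

In setting ii) we need $\Pm(E_v)>0$. By conformal invariance, the component of $i$ in $\V^v$ is not relatively compact in $\HH$ with probability $\theta(v)>0$. It is a.s.\ bounded, because the dyadic half-annuli around $0$ contain separating excursions independently and with the same positive probability. By scaling, for some small $y>0$, the component of $iy$ in $\V^v\cap O$ has points of arbitrarily small height with positive probability. This event is decreasing, and so is the event that the segment $[iy,z_0]$ is vacant. We conclude by the FKG inequality.
\end{proof}

\subsection{Connection to the lattice boundary}

\begin{proposition}\label{prop:arm}
For every $u<\pi/3$ there are $p>0$, $j_0$ and $n_0$ such that $\Pm(S_I^u)\ge p$ for all $n$ and all admissible arcs $I$.
\end{proposition}

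\begin{proof}
By Lemma~\ref{lem:many} and Fatou's lemma, we can fix $l\ge6$ such that $e^{-uC_1}\E[N_l^u]\ge3$ in setting ii).

Let $I$ be admissible with $n\delta_I\ge2^ln_0$. Consider the subarcs $J$ of $I$ with $\delta_J=2^{-l}\delta_I$ which meet $(x_I-\delta_I/16,x_I+\delta_I/16)$. They are admissible, and satisfy $G_J\subset G_I$ and $W_J\subset W_I$. Call $J$ \emph{open} if both of the following hold:
\begin{itemize}
\item some lattice path in $G_I$ joins $Q_I$ to $Q_J$, stays at height greater than $\delta_J/2$, and avoids $\omega_u^n\cap W_I$;
\item no excursion of $\omega_u^n\cap W_I$ blocks $J$.
\end{itemize}
Let $X\le2^l$ be the number of open arcs. Both conditions are decreasing, and the second has probability at least $e^{-uC_1}$ by Lemma~\ref{lem:block}~a). The first holds if there is such a path in $\V_n^u$. In setting ii), the event that a given box counts towards $N^u_l$ is witnessed by a vacant polygon with the required path in its interior. So the FKG inequality and \eqref{eq:transfer} give $\E[X]\ge2$, provided that $j_0$ and $n_0$ are large enough. We fix them accordingly.

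The set of open arcs does not depend on the excursions in $\bigcup_JW_J$. For the first condition this is because of the height constraint, and for the second it follows from \eqref{eq:disjoint}. Thus the events $S_J^u$ are independent of each other and of the set of open arcs. By \eqref{eq:glue}, $S_I^u$ occurs as soon as $S_J^u$ occurs for an open $J$. Consequently, if $p\le2^{-l}$ and $\Pm(S_J^u)\ge p$ for all these $J$, then
\begin{equation}\label{eq:induction}
\Pm(S_I^u)\ge\E\big[1-(1-p)^X\big]\ge\frac p2\,\E[X]\ge p.
\end{equation}

If instead $n_0\le n\delta_I<2^ln_0$, then $Z_I$ contains a bounded number of vertices, so $\mu_n(W_I)$ is bounded. The event $S_I^u$ occurs when $\omega^n_u\cap W_I$ is empty, as one can follow the axis of the stem. Its probability is thus at least some $p\in(0,2^{-l}]$ depending only on $u$, $l$ and $n_0$. Induction on the scale using \eqref{eq:induction} completes the proof.
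\end{proof}

\begin{proposition}\label{prop:lower}
For every $u<\pi/3$, we have $\liminf_{n}\Pm\big(0\conn{\V_n^u}\widehat\partial\D_n\big)\ge\theta(u)$.
\end{proposition}

\begin{proof}
Fix $v\in(u,\pi/3)$, and take $p,j_0,n_0$ from Proposition~\ref{prop:arm}. Let $L\ge1$, let $m$ be large, and let $n$ be large given $m$. Let $\CC$ be the cluster of $0$ among the vertices of $\V_n^v$ of height greater than $\delta_m/2$. Let $A$ be the set of arcs $I$ with $Q_I\cap\CC\ne\varnothing$. These arcs have generation at most $m$. By \eqref{eq:transfer} and Lemma~\ref{lem:many},
\begin{equation}\label{eq:large}
\liminf_{m\to\infty}\liminf_{n\to\infty}\Pm(|A|\ge Lm)\ge\liminf_{m\to\infty}\Pm\Big(\sum_{j\le m}N_j^v\ge Lm\Big)\ge\theta(v).
\end{equation}

\emph{Step 1: free arcs.} Call an arc $I$ of generation at least $j_0$ \emph{free} if $I^+\in A$ and no dyadic subarc of $I$, including $I$ itself, belongs to $A$. Let $\CF(A)$ be the set of free arcs. They are admissible and pairwise disjoint, and
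\begin{equation}\label{eq:free}
|A|/2-2^{j_0}\le|\CF(A)|\le2|A|.
\end{equation}
For the lower bound, call the maximal strict subarcs of $J\in A$ which belong to $A$ the successors of $J$. There are at most $|A|$ successors in total, so at least half of the arcs of $A$ have at most one. Each such arc has a child with no subarc in $A$, and at most $2^{j_0}$ arcs have generation less than $j_0$.

If $I$ is free, then $\CC$ avoids $\bigcup_{J\subset I}Q_J$, so neither $\CC$ nor its neighbors meet $Z_I$. Changing the excursions in $W_I$ thus leaves $\CC$ unchanged. Hence, for every deterministic $A_0$,
\begin{equation}\label{eq:stopping}
\{A=A_0\}\text{ is determined by the excursions of }\omega^n_v\text{ outside }\textstyle\bigcup_{I\in\CF(A_0)}W_I.
\end{equation}

\emph{Step 2: few blocking excursions.} Declare two arcs adjacent if the closures of their boxes intersect. This graph has bounded degree. If $A\neq\varnothing$, then $A$ is connected in it and contains the arc of generation $0$. There are at most $e^{Ck}$ such sets $A_0$ of size $k$. For each of them, the exponential formula for Poisson processes, Lemma~\ref{lem:block}~b) and \eqref{eq:free} give
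\[
\Pm\Big(\sum_{e\in\omega_v^n}w_{\CF(A_0)}(e)>Mk\Big)\le e^{Ck-cMk}.
\]
Fix a constant $M$ so large that the sum of these probabilities over all $A_0$ of size $k$ is at most $2^{-k}$. We sum over $k\ge m$ and use Lemma~\ref{lem:block}~c) and \eqref{eq:free}. It follows that on $\{|A|\ge Lm\}$, outside an event of probability at most $C2^{-m}$,
\[
|\CF(A)|\ge\frac{|A|}3,\qquad\sum_{e\in\omega_v^n}w_{\CF(A)}(e)\le M|A|,\qquad\max_{e\in\omega^n_v}w_{\CF(A)}(e)\le C_2m.
\]
In this case at least $|A|/6$ free arcs are blocked by at most $6M$ excursions of $\omega_v^n$. Each of these arcs shares a blocking excursion with at most $6MC_2m$ others. A greedy choice yields the following event $\mathcal G$: there are at least $\ell:=L/(36MC_2+6)$ free arcs, each blocked by at most $6M$ excursions of $\omega_v^n$, and no excursion of $\omega^n_v$ blocks two of them. Thus
\begin{equation}\label{eq:good}
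\Pm(\mathcal G)\ge\Pm(|A|\ge Lm)-C2^{-m}.
\end{equation}

\emph{Step 3: sprinkling.} Fix $A_0$. Condition on the excursions of $\omega_v^n$ outside $\bigcup_{I\in\CF(A_0)}W_I$, but not on their labels. By \eqref{eq:disjoint} and \eqref{eq:stopping}, this determines the event $\{A=A_0\}\cap\mathcal G$, and on this event a choice of the arcs in the definition of $\mathcal G$.

The labels are independent and uniform on $[0,v]$, and the processes $\omega_u^n\cap W_I$, $I\in\CF(A_0)$, are unaffected by the conditioning. So, independently for each chosen arc $I$, with probability at least $p':=p(1-u/v)^{6M}$, the event $S_I^u$ occurs and all excursions blocking $I$ have label greater than $u$. If this happens for one arc $I$, then by \eqref{eq:glue} every vertex of $Q_{I^+}$ is connected to $\widehat\partial\D_n$ in $\V_n^u$. One of these vertices belongs to $\CC\subset\V_n^v\subset\V_n^u$. Summing over $A_0$, we obtain
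\[
\Pm\big(0\conn{\V_n^u}\widehat\partial\D_n\big)\ge\Pm(\mathcal G)-(1-p')^{\ell}.
\]
The number $p'$ does not depend on $n$, $m$ or $L$. We use \eqref{eq:large} and \eqref{eq:good}, and let $n$, $m$ and $L$ tend to infinity in this order. This gives the lower bound $\theta(v)$, and we conclude by letting $v\downarrow u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:disc}]
A path from $0$ to $\widehat\partial\D_n$ meets $\widehat\partial B_n(1-\eps_n)$, so Proposition~\ref{prop:lower} gives the lower bound. By Proposition~\ref{prop:upper}, the upper limit is at most $\Pm(\overline{\CC^u}\not\subset B(r))$ for every $r\in(1/2,1)$. This tends to $\theta(u)$ as $r\to1$, by Theorem~\ref{the:cont}. The convergence of the capacity is part of Proposition~\ref{prop:upper}.
\end{proof}

\appendix

\section{Appendix: The CLE loop and the SLE loop measure}\label{app:cle}

\begin{proof}[Proof of Lemma~\ref{lem:cle} for $\kappa>8/3$]
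For an annulus $\mathbb A$, let $\psi(\mathbb A)$ be the probability that no cluster of the loop soup in $\mathbb A$ surrounds the hole. This is conformally invariant. It is positive, since $\psi(\D\setminus\overline{B(r)})\ge\sP(\overline V\subset B(r))$, and $\sP$ charges domains of arbitrarily small capacity by \eqref{eq:ars}. Let $\sP'(\dd V)=\psi(\D\setminus\overline V)\sM_\D(\dd V)$ on loops surrounding $0$. We first show that $\sP'$ satisfies \eqref{eq:restriction}.

Fix $D\in\CU$ and Jordan domains $V,O\in\CU$ with $\overline V\subset O$ and $\overline O\subset D$. Let $\CL_V$ consist of the loops of $\CL$ which avoid $\overline V$. Let $N$ be the event that no cluster of $\CL_V$ surrounds $0$. Let $E$ be the event that no loop of $\CL$ meets both $\overline V$ and $\partial O$. Then $E$ is independent of $\CL_V$, and $\Pm(E)=e^{-\lambda\Lambda_\D(\overline V,\partial O)}>0$.

On $E$, the loops of $\CL\setminus\CL_V$ lie in $O$. So on $E$, if one of $D^*(\CL)$ and $D^*(\CL_V)$ contains $\overline O$, the two are equal. Given $D^*(\CL)=D'\supset\overline O$, the events $E$ and $N$ depend only on the loops in $D'$, which form a loop soup. Therefore
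\[
\Pm(E)\,\Pm\big(N,\ \overline O\subset D^*(\CL_V)\big)=\int\I\{\overline O\subset D'\}\,e^{-\lambda\Lambda_{D'}(\overline V,\partial O)}\,\psi(D'\setminus\overline V)\,\sK_D(\dd D').
\]
We divide by $\Pm(E)$, note that $\Lambda_\D(\overline V,\partial O)-\Lambda_{D'}(\overline V,\partial O)=\Lambda_\D(\partial V,\D\setminus D')$, and let $O$ decrease to $\overline V$.

The union of the clusters of $\CL_V$ meeting a given compact subset of $\D\setminus\overline V$ stays away from $\partial\D$, because $\CL_V\subset\CL$. It also stays away from $\partial V$, by a conformal map exchanging the two boundary components. Hence on $N$ we have $\overline O\subset D^*(\CL_V)$ once $O$ is close enough to $\overline V$. We obtain
\[
\psi(\D\setminus\overline V)=\int\I\{\overline V\subset D'\}\,e^{\lambda\Lambda_\D(\partial V,\D\setminus D')}\,\psi(D'\setminus\overline V)\,\sK_D(\dd D').
\]
Multiplying by $\sM_\D(\dd V)$ and using Theorem~\ref{the:zhan} gives \eqref{eq:restriction} for $\sP'$.

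By \eqref{eq:mult}, both $\nu=\sP$ and $\nu=\sP'$ thus satisfy
\[
\int\I\{\overline V\subset D\}\CR(V)\,\nu(\dd V)=\widehat\sK_D(1)\,\widehat\nu(1)\qquad\text{for all }D\in\CU.
\]
Take $D=B(1/2)$. The choice $\nu=\sP$ shows that $\widehat\sK_D(1)>0$. For $\nu=\sP'$ the left-hand side is finite, by the last part of Theorem~\ref{the:zhan} and a sum over dyadic scales. So $0<\widehat{\sP'}(1)<\infty$. The probability measures $\CR\cdot\,\sP/\widehat\sP(1)$ and $\CR\cdot\,\sP'/\widehat{\sP'}(1)$ therefore agree on the events $\{\overline V\subset D\}$, $D\in\CU$. These form a $\pi$-system generating the $\sigma$-field on Jordan domains, see \cite{We}. Hence $\sP$ is a multiple of $\sP'$, and we absorb the constant into $\psi$.
\end{proof}

\section{Appendix: Random walk estimates}\label{app:rw}

\begin{lemma}\label{lem:capconv}
For a polygon $K\subset\D$, we have $\capa_n(K)\to\capa(K)$ as $n\to\infty$. For a polygon $K\subset\HH$, we have $\capa_n(\phi_I(K))\to\capa_\HH(K)$ as $\delta_I\to0$ and $n\delta_I\to\infty$.
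\end{lemma}

\begin{proof}
We prove the second statement; the first is proved in the same way, without rescaling. Each capacity is the minimal Dirichlet energy of a function equal to $1$ on the set and to $0$ on the boundary of the domain.

Let $f$ be smooth, compactly supported in $\HH$ and equal to $1$ near $K$. Transport it to $\D$ by $\phi_I$. Its discrete energy converges to $\int|\nabla f|^2$, which gives the upper bound.

For the lower bound, cut each lattice square into two right triangles and interpolate the discrete minimizer affinely on each. The Dirichlet integral of the interpolation equals the discrete energy. Pull it back by the affine map tangent to $\phi_I$ at $0$. For each $\eps>0$, the result eventually equals $1$ on the points at distance at least $\eps$ from the complement of $K$, and has compact support in $\{\Im w>-\eps\}$. Its energy is at least the capacity of this condenser, which tends to $\capa_\HH(K)$ as $\eps\to0$.
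\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:block}]
We first show that for all $z$, $n$ and $\delta>0$,
\begin{equation}\label{eq:crossing}
\mu_n\big(e\text{ meets }B(z,\delta/8)\text{ and has diameter at least }\delta\big)\le C.
\end{equation}
Such an excursion visits both $K=B(z,\delta/8)$ and the complement $K'$ of $B(z,\delta/4)$. By time reversal, at the cost of a factor $2$, we may assume that it has a crossing from $K$ to $K'$. Decompose according to the last vertex of $K$ in the crossing. The $\mu_n$-integral of the number of crossings is then
\[
\sum_{y\in K\cap\D_n}4P_y(\text{the walk hits }K'\text{ before returning to }K).
\]
This is at most the effective conductance between $K$ and $K'$ in $n^{-1}\Z^2$, which is bounded by testing with a Lipschitz cutoff function. This proves \eqref{eq:crossing}.

a) An excursion in $B_I$ either reaches height $\delta_I/32$, or goes from the stem of $G_I$ to one of the two sides of $Z_I$. It starts within distance $1/n$ of $\partial\D$, so in both cases its diameter is at least $c\delta_I$. Cover $G_I$ by a bounded number of disks and use \eqref{eq:crossing}.

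b) Let $G_I'=\phi_I([-\frac14,\frac14]\times(0,1])\cup\phi_I([-3,3]\times[\frac18,4])$. If $I$ and $J$ are disjoint and $G_J$ meets $G'_I$, then $\delta_J/\delta_I\in[1/24,16]$ and $J$ is within distance $C\delta_I$ of $I$. So for $I\in\CF$, the set $G_I'$ meets a bounded number of the sets $G_J$, $J\in\CF$. By the invariance principle, a walk started in $G_I$ stays in $G_I'$ until it is killed with probability at least $c$. We apply the strong Markov property repeatedly, at times when new sets are entered. It follows that the number of sets $G_J$, $J\in\CF$, visited by the walk has an exponential tail, uniformly in $\CF$ and in the starting point.

Let $\sigma$ be the first time at which, for some $I\in\CF$, the excursion has visited both $G_I$ and the complement of $Z_I$. If $\sigma=\infty$ then $w_\CF=0$, and $\mu_n(\sigma<\infty)\le C_1|\CF|$ by a). Before $\sigma$, the excursion has met at most one of the sets $G_I$, by \eqref{eq:disjoint}. The strong Markov property at $\sigma$ gives $\mu_n(w_\CF\ge l)\le C|\CF|e^{-cl}$ for all $l\ge1$, and b) follows.

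c) Let $\delta=\delta_{m+1}$ and $Y(z)=1+\delta-|z|$. For an excursion $X$, set $\sigma_0=0$, and let $\sigma_{i+1}$ be the first time after $\sigma_i$ at which $X$ is outside the disk $B(X_{\sigma_i},Y(X_{\sigma_i})/2)$. Let $\Sigma$ be the number of $i\ge1$ for which $\sigma_i$ precedes the killing time. The excursion is covered by $\Sigma+1$ of these disks.

Let $\CF$ be as in the statement, and consider one such disk, of radius $\varrho$. If it meets $G_I$ with $I\in\CF$, then $\varrho\le4\delta_I$, because $Y\ge\varrho$ on the disk and $Y\le4\delta_I$ on $G_I$. The number of such arcs with $\delta_I\le C\varrho$ is bounded. If $\delta_I>C\varrho$ and $C$ is large, then the disk can only meet the stem of $G_I$, so its center lies over $I$. There is at most one such $I$ in $\CF$. Hence $w_\CF\le C(\Sigma+1)$, simultaneously for all $\CF$.

It remains to bound $\Sigma$. Start an unkilled walk at $z\in\D_n$, and let $z'$ be its exit point from $B(z,Y(z)/2)$. Let $\mathbf n$ be a unit vector with $z=|z|\mathbf n$, and put $\zeta=\langle z'-z,\mathbf n\rangle/Y(z)$. Then $|\zeta|\le1$ and $0\le Y(z')\le Y(z)(1-\zeta)$. By the symmetries of the lattice, $\zeta$ has mean zero and second moment at least $1/8$. Since $\sqrt{1-\zeta}\le1-\zeta/2-c\zeta^2$, we get
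\[
\E\big[\sqrt{Y(z')}\big]\le(1-c)\sqrt{Y(z)}.
\]
We have $\delta\le Y\le2$ on $\D$. Moreover $\mu_n(\Sigma\ge1)\le C/\delta$, by \eqref{eq:crossing} applied to a cover of $\widehat\partial\D_n$. The strong Markov property therefore gives
\[
\mu_n(\Sigma\ge l+1)\le C\delta^{-3/2}(1-c)^l.
\]
Taking $l$ to be a large constant multiple of $m$ proves c).
\end{proof}

\end{document}
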